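# Directed Spanners Below the Square-Root Barrier

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the problem of finding a sparsest spanner of an $n$-vertex directed graph. It is the basic special case of directed network design with distance constraints, including the buy-at-bulk spanners of Grigorescu, Kumar, and Lin. The best known approximation ratio has been $\tilde O(\sqrt n)$ since the work of Berman, Bhattacharyya, Makarychev, Raskhodnikova, and Yaroslavtsev (ICALP 2011), even for unit lengths and stretch 5.

We prove two results.

1. There is a randomized polynomial-time $O(n^{0.499})$-approximation for directed spanners, for *every stretch* and *arbitrary edge lengths*. More generally, for any terminal pairs and distance budgets, the algorithm meets all budgets exactly using $O(n^{0.499}(\mathsf{OPT}+n))$ edges. Here the lengths may be negative. For unit lengths and polylogarithmic stretch, the exponent improves to $0.495$.
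2. For unit lengths and every fixed stretch $\kappa\ge6$, the flow LP for directed spanners has integrality gap $\Omega(n^{1/2-1/(\kappa-3)-\eta})$ for every $\eta>0$. The previous bound was $\tilde\Omega(n^{1/3-\eta})$. Hence the earlier rounding is essentially optimal, and our algorithm beats the integrality gap by a polynomial factor.

## 1 Introduction

A *spanner* is a sparse subgraph that keeps distances within prescribed budgets. A directed graph may have no sparse spanner at all, so the natural goal is to approximate the sparsest one. Grigorescu, Kumar, and Lin [GKL23, GKL24] extended this problem to edge costs, economies of scale, and negative lengths. Their model, the *buy-at-bulk spanner*, becomes the following problem when every edge has upfront cost one and pay-per-use cost zero. We write $d_F$ for distances in an edge set $F$, and $d$ for distances in the input graph.

**Definition 1.1** (Pairwise Spanner).

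**Instance:** A simple directed graph $G=(V,E)$ on $n$ vertices, with lengths $\ell_e\in\mathbb Q$ and no negative cycle. A set $D$ of ordered pairs of distinct vertices, with rational budgets $\mathrm{Dis}(s,t)\ge d(s,t)$.

**Objective:** Find a smallest $F\subseteq E$ that *resolves* every $(s,t)\in D$, meaning that $d_F(s,t)\le \mathrm{Dis}(s,t)$. The minimum size is denoted by $\mathsf{OPT}$.

*Directed $\kappa$-Spanner* is the case with nonnegative lengths, $D=E$, and $\mathrm{Dis}(s,t)=\kappa\cdot d(s,t)$. The number $\kappa\geq 1$ is the *stretch*.

The standard approach to these problems has two parts. If the feasible paths of a pair cover many vertices, a random root resolves the pair. The other pairs are resolved by rounding a flow LP. For Directed $\kappa$-Spanner, this approach gave ratio $\tilde O(n^{2/3})$ [DK11] and then $\tilde O(\sqrt n)$ [BBMRY13]. The latter is still the best known bound for $\kappa>4$, as recorded in [GKL24]. The two parts balance exactly at $\sqrt n$, which raises the following question.

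> *Can directed spanners be approximated within a factor polynomially smaller than $\sqrt n$?*

The largest known integrality gap of the flow LP is $\tilde\Omega(n^{1/3-\eta})$ [DK11], so there is a second question.

> *Could a better rounding of the flow LP give such a ratio?*

We show that the first answer is yes and the second is no.

### 1.1 Our Contributions

#### 1.1.1 Directed spanners

We prove the main theorem in Section 2.

**Theorem 1.2.** *There is a randomized algorithm for Pairwise Spanner that runs in expected polynomial time and returns a feasible solution with $O(n^{0.499}(\mathsf{OPT}+n))$ edges. For unit lengths and polylogarithmic budgets, the bound is $O(n^{0.495}(\mathsf{OPT}+n))$.*

Lengths and budgets are given in binary. There is no assumption on their magnitudes, and no budget is violated.

If every vertex belongs to a terminal pair, then $\mathsf{OPT}\ge n/2$. This holds for spanners once isolated vertices are deleted, which gives the following.

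**Corollary 1.3.** *Directed $\kappa$-Spanner has a randomized $O(n^{0.499})$-approximation for arbitrary lengths and every $\kappa\ge1$. So does every Pairwise Spanner instance in which all vertices are terminals, such as additive spanners. For unit lengths and polylogarithmic $\kappa$, Directed $\kappa$-Spanner has a randomized $O(n^{0.495})$-approximation.*

We have not optimized the exponents. The results concern the number of edges, and do not improve the ratios for general buy-at-bulk costs.

#### 1.1.2 The flow LP

The flow LP of [DK11] minimizes $\sum_e x_e$ over capacities $x\ge0$. For each terminal pair separately, the capacities must support one unit of flow on paths that meet the budget. We prove the following in Section 5.

**Theorem 1.4.** *For every fixed integer $\kappa\ge6$ and every $\eta>0$, the flow LP for unit-length Directed $\kappa$-Spanner has integrality gap $\Omega(n^{1/2-1/(\kappa-3)-\eta})$ for infinitely many $n$.*

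For large constant stretch, Corollary 1.3 therefore cannot be proved by comparing a solution with the LP value.

#### 1.1.3 Summary

| Directed $\kappa$-Spanner | This paper | Previous result |
|---|---|---|
| Ratio, arbitrary lengths and stretch | $O(n^{0.499})$ | $\tilde O(\sqrt n)$ [BBMRY13] |
| Ratio, unit lengths and constant $\kappa\ge5$ | $O(n^{0.495})$ | $\tilde O(\sqrt n)$ [BBMRY13] |
| Flow LP gap, large constant $\kappa$ | $\Omega(n^{1/2-\eta})$ | $\tilde\Omega(n^{1/3-\eta})$ [DK11] |

### 1.2 High-level technical overview

Suppose that $\mathsf{OPT}\approx n$ and that the target ratio $\alpha$ is slightly below $\sqrt n$. After we sample random roots, the feasible paths of each remaining pair cover at most $g\alpha$ vertices, where $g=n/\alpha^2$ is a small power of $n$. The rounding of [BBMRY13] would lose a factor of $g\alpha$, so we must save the factor $g$.

**Rounding or cutting.** We maintain edge weights $x$ whose total is about $\mathsf{OPT}$. In each round, we either resolve a constant fraction of the pairs or find an inequality that $x$ violates and every small *integral* solution satisfies. These inequalities need not hold for fractional flows. This is how we get past the integrality gap.

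**Rich pairs.** Sampling edges according to $x$ replaces a prefix and a suffix of an optimal path. We call a possible middle part a *route*. If routes join many combinations of first and last vertices, we can sample those vertices at a low rate and connect them directly.

**The remaining pairs.** Two routes that cross can be recombined into a new route. So if few combinations are joined, the routes ending at a typical vertex stay inside a small vertex set, which we call a *tube*. Guessing one optimal edge now nearly determines the optimal paths through it, then the other edges of those paths, and so on. Within four steps this growth slows down, and we obtain a cheap partial solution.

**Long routes.** These arguments need routes with few edges left to buy. We show that many long routes with little overlap also make a pair rich. The main ingredient is a bound on the number of long paths that fit into a small vertex set, valid for arbitrary lengths.

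### 1.3 Related work

**Directed spanners.** With unit lengths, the approximability is $\Theta(\log n)$ for stretch 2 (see [Kor01]). Ratio $\tilde O(n^{1/3})$ is known for stretch 3 and 4 [BBMRY13, DZ16]. For stretch at least 3, ratio $2^{\log^{1-\eta}n}$ is impossible unless NP has quasipolynomial-time algorithms [EP07]. Polynomial integrality gaps persist in the Lasserre hierarchy [DNZ19].

**Directed network design.** Directed Steiner Forest has an $O(n^{2/3+\eta})$-approximation [BBMRY13], and unit-length pairwise spanners have an $\tilde O(n^{3/5+\eta})$-approximation [CDKL20]. For weighted spanners and unit-demand buy-at-bulk spanners with polynomially bounded integer lengths, [GKL23, GKL24] obtain $\tilde O(n^{4/5+\eta})$.

**Techniques that we borrow.** The division into thick and thin pairs comes from [FKN12, BGJRW12, DK11]. The round-or-cut method goes back to [CFLP00], and we implement it with multiplicative weights [AHK12]. Section 3 adapts the idea of growing neighborhoods from guessed elements, used for Densest $k$-Subgraph, Minimum $k$-Union, and Red-Blue Set Cover [BCCFV10, CDM17, CMV23].

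Section 4 uses path packing in the style of [GK07], roundtrip spanners [CDG20], and Seymour's theorem [Sey95]. Lemma 4.2 is a weighted relative of the bounds on long edge-disjoint paths in [CK03, VV04].

Section 5 combines Behrend's spheres [Beh46], Hesse's alternating product [Hes03], and random matchings as in [CHK11, DK11]. Its second coordinate is inspired by dense graphs made of large induced matchings [AMS12].

### 1.4 Organization

Section 2 proves Theorem 1.2 using two lemmas as black boxes. The lemma on small unions is proved in Section 3, and the lemma on long routes in Section 4. Section 5 proves Theorem 1.4.

## 2 An $O(n^{0.499})$-approximation for Directed Spanners

We prove Theorem 1.2. We assume that $n$ exceeds a suitable constant. The notations $\tilde O$ and $\tilde\Omega$ hide factors polylogarithmic in $n$.

We may assume that all lengths are positive integers. First use shortest-path potentials to make them nonnegative, shifting each budget by the potential difference of its terminals. Then clear denominators. Finally, replace each length $\ell_e$ by $n\ell_e+1$ and each budget $B$ by $nB+n-1$. None of these steps changes which simple paths are *feasible*, that is, within budget.

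Let $\varepsilon=1/982$, and let $c$ be a large integer constant chosen in Section 4. Set
$$
\alpha=\lceil n^{1/2-\varepsilon}\rceil,\quad g=\lceil n^{2\varepsilon}\rceil,\quad Q=g\alpha,\quad \Lambda=\lceil4\log_2n\rceil,\quad H=g^{10}\Lambda^c,\quad \tau=200g^2H .
$$
Then $\alpha Q\ge n$ and $e^{-\Lambda}\le n^{-5}$. The number $M\geq n$ is our guess of an upper bound on $\mathsf{OPT}$. We aim to buy $\tilde O(\alpha M)$ edges.

### 2.1 Resolving thick pairs

For a pair $p=(s,t)$, let $V_p=\{v: d(s,v)+d(v,t)\le\mathrm{Dis}(p)\}$. Call $p$ *thick* if $|V_p|>n^2/(100\alpha M)$, and *thin* otherwise.

Choose each vertex independently with probability $\min\{1,100\Lambda\alpha M/n^2\}$. Buy a shortest-path in-tree and a shortest-path out-tree at every chosen vertex. This costs $O(\Lambda\alpha M)$ edges in expectation. With probability at least $1-n^{-3}$, every thick pair has a chosen vertex in $V_p$ and is resolved. We repeat the experiment until it succeeds with $O(\Lambda\alpha M)$ edges.

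Every thin pair satisfies
$$
|V_p|\le Q/100,\qquad\text{and}\qquad |V_p|\le\alpha/100\ \text{ if } M\ge gn. \tag{1}
$$

For a vector $x$ indexed by edges, we call $x(A)=\sum_{e\in A}x_e$ the *mass* of $A$. Sections 2.2–2.4 prove the following.

**Lemma 2.1** (Round or cut). *Let $D$ consist of $k\ge1$ thin pairs, and let $x\in\mathbb Q^E_{\ge0}$ satisfy $x(E)=M$. In expected polynomial time we can find $F\subseteq E$ and $z\in[0,1]^E$, whose entries have $\mathrm{poly}(n)$ bits, such that:*

1. *$|F|=\tilde O(\alpha M)$ and $x\cdot z\le1/10$.*
2. *Either $F$ resolves at least $k/10$ pairs, or $z(F^*)\ge1/2$ for every set $F^*$ of at most $M$ edges that resolves all of $D$.*

Fix $D$ and $x$. To *sample at rate $r$* is to take each edge $e$ independently with probability $\min\{1,rx_e\}$. The sample has expected size at most $rM$, and it misses a set $A$ with probability at most $e^{-rx(A)}$.

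### 2.2 Resolving easy pairs

For a source $s$, set $\phi_s(s)=0$. For $v\ne s$ and real $\theta$, let
$$
I_s(v,\theta)=\{(a,v)\in E:\ \phi_s(a)+\ell_{av}\le\theta\},
$$
and define the labels
$$
\phi_s(v)=\min\{\theta: x(I_s(v,\theta))\ge1/\alpha\},\qquad 
\phi'_s(v)=\min\{\theta: x(I_s(v,\theta))\ge1/Q\},
$$
where $\min\emptyset=\infty$. Lengths are positive, so a finite label $\phi_s(v)$ depends only on smaller labels. The labels are therefore well defined and can be computed in increasing order, as in Dijkstra's algorithm. They satisfy $d(s,v)\le\phi'_s(v)\le\phi_s(v)$. When $\phi'_s(v)$ is finite, the set $\mathrm{In}_s(v)=I_s(v,\phi'_s(v))$ has mass at least $1/Q$.

For a sink $t$, define $\psi_t$, $\psi'_t$, and $\mathrm{Out}_t$ in the same way with all edges reversed.

Buy a sample $F_1$ at rate $\alpha\Lambda$. With probability $1-O(n^{-3})$, it meets every set $I_s(v,\phi_s(v))$ with $\phi_s(v)<\infty$, and the corresponding sets for sinks. Induction on the labels then gives
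$$
d_{F_1}(s,v)\le\phi_s(v),\qquad d_{F_1}(v,t)\le\psi_t(v)\qquad\text{for all } s,t,v. \tag{2}
$$

A *bridge* for $p=(s,t)$ is an edge $(a,b)$ with $\phi_s(a)+\ell_{ab}+\psi_t(b)\le\mathrm{Dis}(p)$. Call $p$ *easy* if its bridges have mass at least $1/\alpha$. With probability $1-O(n^{-3})$, the set $F_1$ contains a bridge for every easy pair, and so resolves all of them.

**Definition 2.2.** A *route* for $p=(s,t)$ is a walk $R$, possibly without edges, from a *start* $u\ne s$ to an *end* $w\ne t$, such that
$$
\phi'_s(u)+\ell(R)+\psi'_t(w)\le\mathrm{Dis}(p).
$$
The *value* of $R$ at a visit to a vertex $v$ is $\phi_s'(u)$ plus the length of $R$ up to that visit.

All vertices of a route lie in $V_p$. Two further facts follow directly from the definition.

* **Completion.** If (2) holds, then $p$ is resolved by $F_1$, a route from $u$ to $w$, one edge of $\mathrm{In}_s(u)$, and one edge of $\mathrm{Out}_t(w)$.
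* **Switching.** Suppose that routes $R$ and $R'$ visit $v$, and that the value of $R$ there is at most that of $R'$. Then following $R$ up to $v$ and $R'$ afterwards gives a route.

For $v\in V_p\setminus\{s\}$, call $(a,v)$ an *entry edge* of $v$ if $\phi_s(a)+\ell_{av}<\phi_s(v)$. Call it *rare* if $\phi_s(a)+\ell_{av}<\phi'_s(v)$. For $v\in V_p\setminus\{t\}$, define *exit edges* and rare outgoing edges symmetrically. The minimality of the labels and (1) give:

> **(M)** The entry edges of any one vertex have mass below $1/\alpha$, and so do its exit edges. All rare edges for $p$ together have mass at most $2|V_p|/Q\le 2/100$.

**Claim 2.3.** *Let $P$ be a feasible simple $s\leadsto t$ path with no bridge and no rare edge. Then $P$ has a subpath, its* core, *that is a route. On $P$, the core is preceded by an entry edge of its start and followed by an exit edge of its end.*

*Proof.* Let $u$ be the first vertex of $P$ with $\phi_s(u)>\ell(P[s,u])$. It exists, because otherwise the last edge of $P$ would be a bridge. We have $u\neq s$, and the preceding vertex $a$ satisfies
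$$
\phi_s(a)+\ell_{au}\le\ell(P[s,u])<\phi_s(u).
$$
So $(a,u)$ is an entry edge. Since it is not rare, $\phi'_s(u)\le\ell(P[s,u])$. Since it is not a bridge, $\psi_t(u)>\ell(P[u,t])$.

Let $w$ be the last vertex of $P$ with $\psi_t(w)>\ell(P[w,t])$. It is $u$ or comes after $u$. By the symmetric argument, the edge after $w$ is an exit edge and $\psi'_t(w)\le\ell(P[w,t])$. Hence $P[u,w]$ is a route. ∎

### 2.3 Resolving rich pairs

Let $\mathrm{rt}(a,b)=d(a,b)+d(b,a)$. We use the following result on roundtrip spanners.

**Theorem 2.4** ([CDG20, Theorem 2]). *Given a directed graph with positive integer lengths and an integer $j\geq1$, one can find in polynomial time a set $F_0$ of $O(jn^{1+1/j}\log n)$ edges such that $d_{F_0}(a,b)+d_{F_0}(b,a)\le(2j-1)\,\mathrm{rt}(a,b)$ for all $a,b$.*

Take $j=\lceil\log_2n\rceil$. Then $|F_0|=\tilde O(n)$ and $d_{F_0}(a,b)\le\Lambda\,\mathrm{rt}(a,b)$.

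Call an edge *free* if it belongs to $F_0$ or has $x_e\ge1/\alpha$. Call it *light* otherwise. There are $\tilde O(\alpha M)$ free edges, and we buy them all. The *price* of a walk is its number of light edges, counted with multiplicity. A shortest walk of price at most $h$ between two given vertices can be found by dynamic programming.

**Definition 2.5.** A pair is *rich* if there are integers $n_1,n_2\ge g$ and $h\ge1$, with $n_1n_2\ge Qh$, for which the following holds. There are $n_1$ distinct starts, and each of them has routes of price at most $h$ to $n_2$ distinct ends.

**Lemma 2.6.** *Assume (2). By buying $\tilde O(\alpha M)$ further edges in expectation, we can resolve all rich pairs with probability $1-O(n^{-3})$.*

*Proof.* Round $n_1,n_2$ down and $h$ up to powers of two. This leaves $O(\log^3n)$ possible triples, each with $n_1,n_2\ge g/2$ and $n_1n_2\ge Qh/8$. For each triple, do the following.

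Put each vertex into a set $U$ with probability $\min\{1,\Lambda/n_1\}$, and independently into a set $W$ with probability $\min\{1,\Lambda/n_2\}$. For every $(u,w)\in U\times W$, buy a shortest $u\leadsto w$ walk of price at most $h$, if one exists. The expected number of light edges on these walks is at most
$$
\Lambda^2n^2h/(n_1n_2)\le8\Lambda^2n^2/Q\le8\Lambda^2\alpha n .
$$
Also buy a sample, at rate $Q\Lambda$, of the edges that enter $U$ or leave $W$. Its expected size is at most $Q\Lambda M(\Lambda/n_1+\Lambda/n_2)\le4\Lambda^2\alpha M$.

Consider a pair that is rich with this triple. Except with probability $2e^{-\Lambda}$, the set $U$ contains one of its $n_1$ starts $u$, and $W$ contains one of the $n_2$ ends $w$ belonging to $u$. The walk bought for $(u,w)$ is then a route. Except with probability $2e^{-\Lambda}$, the sample meets both $\mathrm{In}_s(u)$ and $\mathrm{Out}_t(w)$. Completion and a union bound finish the proof. ∎

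### 2.4 Resolving the remaining pairs

A route from $u$ to $w$ is *remote* if it visits a vertex $v$ such that no route from $u$ through $v$ to $w$ has price at most $H$. We prove the next lemma in Section 4.

**Lemma 2.7** (Long routes). *For a thin pair $p$, a deterministic polynomial-time procedure either certifies that $p$ is rich or finds a vector $y_p\in\mathbb Q^E_{\ge0}$, with $\mathrm{poly}(n)$ bits, such that:*

1. *$x\cdot y_p\le1/100$.*
2. *$y_p(P)\ge1$ for every path $P$ as in Claim 2.3 whose core is remote.*

The other routes can be localized. Call a start *busy* if it has routes of price at most $2H$ to at least $200gH$ distinct ends. If at least $\alpha/100$ starts are busy, this certifies that $p$ is rich, with $h=2H$.

The *tube* $T_p(w)$ is the set of all vertices on routes that end at $w$, have price at most $H$, and have a start that is not busy. Call the end $w$ *wide* if $|T_p(w)|>\tau$. Busy starts and tubes can be computed by dynamic programming.

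**Claim 2.8.** *$\sum_w|T_p(w)|\le\tau\alpha/100$. In particular, at most $\alpha/100$ ends are wide.*

*Proof.* Suppose that $v$ lies in the tubes of $j$ ends. Choose a witnessing route through $v$ for each of them, and let $R$ be the one of smallest value at $v$. By switching, the start of $R$ has routes of price at most $2H$ to all $j$ ends. This start is not busy, so $j<200gH$. Summing over $v\in V_p$ gives at most $200gH\cdot Q/100=\tau\alpha/100$. ∎

Set
$$
\lambda=\frac{k}{10M},\qquad \gamma=4\Lambda\tau^4,\qquad \beta=\big\lceil(10M)^{1/4}\gamma^{5/2}\big\rceil .
$$
We prove the following in Section 3. Families are indexed, so they may contain equal sets.

**Lemma 2.9** (Small unions). *Let $\mathcal O$ be a family of subsets of $E$, each of size at most $\tau^2$, in which every edge belongs to at most $\lambda\tau^2$ members. In polynomial time we can compute a list $\mathcal L$ of subsets of $E$ with the following property.*

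*Let $\mathcal A\subseteq\mathcal O$ consist of between $k/10$ and $k$ nonempty sets whose union has size at most $M$. Then some $C\in\mathcal L$ contains at least $\max\{1,\lambda|C|/(2\beta)\}$ members of $\mathcal A$ as subsets.*

*Proof of Lemma 2.1.* We will mark some pairs as *done*, and $F$ will resolve those pairs. For every other pair we build a vector $z_p\in[0,1]^E$, and we output $z=\frac1k\sum_pz_p$. To *block* a start is to set $z_p=1$ on its entry edges. To block an end is to do so on its exit edges. By (M), each blocking adds at most $1/\alpha$ to $x\cdot z_p$.

For the analysis, fix a set $F^*$ as in the lemma and a feasible simple path $P_p\subseteq F^*$ for each pair.

**The case $M\ge gn$.** The easy pairs are done. For every other pair, set $z_p=1$ on bridges and rare edges, and block every possible start in $V_p$. By (1) and (M), $x\cdot z_p\le1/10$. By Claim 2.3, $z_p(P_p)\ge1$. So if fewer than $k/10$ pairs are done, then $z(F^*)\ge9/10$. Take $F=F_1$, resampled until it resolves the easy pairs and has size $O(\alpha\Lambda M)$.

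From now on assume $M<gn$. Mark as done the easy pairs, the pairs certified rich by Lemma 2.7, and the pairs with at least $\alpha/100$ busy starts. Call the other pairs *poor*.

**Buying popular edges.** For each poor pair $p$ and each end $w$ that is not wide, let $E(p,w)$ be the set of edges with both endpoints in $T_p(w)$. Each of these sets has size at most $\tau^2$. By Claim 2.8, their total size is at most $k\tau^2\alpha/100$.

Call an edge *popular* if it belongs to more than $\lambda\tau^2$ of these sets. At most $\alpha M/10$ edges are popular. Let $F_2$ initially consist of them. Apply Lemma 2.9 to the sets $E(p,w)$ with the popular edges removed, and let $\mathcal L$ be the resulting list.

**Collecting routes.** Each poor pair keeps a collection of routes contained in $F_2$, with distinct starts and distinct ends. The collections are initially empty. A pair is *saturated* once it has $\nu=4g^2\Lambda$ routes.

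A set $C$ *helps* an unsaturated pair if $F_2\cup C$ contains a route for it whose start and end are both new to its collection. This can be tested by shortest-path computations. While some $C\in\mathcal L\cup\{\emptyset\}$ helps at least $\max\{1,\lambda|C|/(2\beta)\}$ pairs, add $C$ to $F_2$ and give one new route to each pair it helps.

At most $k\nu$ routes are collected in total. So the loop runs in polynomial time, and it adds at most $2\beta k\nu/\lambda=20\beta\nu M$ edges. Since $M<gn$,
$$
\beta\nu=\tilde O\big(g^2(gn)^{1/4}\tau^{10}\big)=\tilde O\big(n^{1/4}g^{89/4}H^{10}\big). \tag{3}
$$
With $H=\tilde O(g^{10})$ and $\varepsilon=1/982$, this is $\tilde O(n^{1/4+489\varepsilon/2})=\tilde O(\alpha)$.

Mark the saturated pairs as done, and buy two independent samples at rate $\alpha$. The first meets each set $\mathrm{In}_s(u)$ with probability at least $1-e^{-1/g}\ge1/(2g)$. The second does the same for each set $\mathrm{Out}_t(w)$. Within one collection these events are independent, because the starts are distinct and the ends are distinct. A saturated pair therefore fails to get both edges for any of its routes with probability at most $(1-1/(4g^2))^\nu\le e^{-\Lambda}$.

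Let $F$ consist of $F_1$, $F_2$, the free edges, the edges of Lemma 2.6, and the last two samples. Its expected size is $\tilde O(\alpha M)$. By completion, it resolves all done pairs with probability $1-O(n^{-3})$. The set of done pairs does not depend on the random choices. We repeat those choices until $F$ resolves all done pairs and has size $\tilde O(\alpha M)$.

**The cut.** For an unsaturated poor pair $p$, begin with $z_p=\min\{1,y_p\}$ coordinatewise. Set $z_p=1$ on bridges and rare edges. Then block the busy starts, the wide ends, and the starts and ends of the collected routes. Adding the contributions in this order gives
$$
x\cdot z_p\le\frac1{100}+\frac1\alpha+\frac2{100}+\frac1{100}+\frac1{100}+\frac{2\nu}{\alpha}\le\frac1{10}.
$$
Hence $x\cdot z\le1/10$.

We claim that fewer than $k/10$ unsaturated poor pairs have $z_p(P_p)<1$. Consider such a pair. Its path $P_p$ has no bridge or rare edge, so it has a core, say from $u$ to $w$. The core is not remote, and neither $u$ nor $w$ is blocked. It follows that the core lies in $T_p(w)$, that $w$ is not wide, and that $u$ and $w$ are new to the collection of $p$.

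Let $A_p$ be the set of unpopular edges of this core. Any set $C\supseteq A_p$ helps $p$. In particular, $A_p\neq\emptyset$, since $C=\emptyset$ helps no pair when the loop ends. Moreover, $A_p\subseteq F^*$, and $A_p$ is a subset of the member of $\mathcal O$ indexed by $(p,w)$.

Section 3 proves Lemma 2.9 in a slightly stronger form, in which each member of $\mathcal A$ may be a *subset* of the member of $\mathcal O$ with the same index. If at least $k/10$ of these pairs existed, that form, applied to the sets $A_p$, would give a set $C\in\mathcal L$ that helps at least $\max\{1,\lambda|C|/(2\beta)\}$ pairs. The loop would then not have ended. This proves the claim.

Thus, if fewer than $k/10$ pairs are done, at least $8k/10$ pairs have $z_p(F^*)\ge1$. Then $z(F^*)\ge1/2$. ∎

### 2.5 Updating the weights

*Proof of Theorem 1.2.* Fix $M$ and resolve the thick pairs. We handle the thin pairs in phases.

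A phase starts with $\omega_e=1$ for all edges. In each round, apply Lemma 2.1 to the unresolved pairs with $x=M\omega/\omega(E)$. If $F$ resolves at least a tenth of them, keep $F$ and end the phase. Otherwise discard $F$ and update $\omega_e\gets\omega_e(1+z_e)$.

Suppose that $M\ge\mathsf{OPT}$, and let $F^*$ be optimal. An unsuccessful round multiplies $\omega(E)$ by $1+x\cdot z/M\le e^{1/(10M)}$. It multiplies $\prod_{e\in F^*}\omega_e$ by at least $2^{z(F^*)}\ge\sqrt2$. After $T$ unsuccessful rounds,
$$
2^{T/2}\le\prod_{e\in F^*}\omega_e\le\omega(E)^M\le n^{2M}e^{T/10}.
$$
So $T\le9M\ln n$. Each round adds $\mathrm{poly}(n)$ bits to the weights, so a phase takes expected polynomial time. After $O(\log n)$ phases, all pairs are resolved using $\tilde O(\alpha M)$ edges.

Run this procedure for $M=n,2n,4n,\dots$, abandoning a guess if a phase has more than $9M\ln n$ unsuccessful rounds. The first successful guess satisfies $M\le2\max\{n,\mathsf{OPT}\}$. Since $1/2-1/982<0.499$, the first statement follows.

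For unit lengths and polylogarithmic budgets, take $\varepsilon=1/182$, and let $H$ be the largest original budget, rounded up. Every route has at most $H$ edges, so no route is remote and Lemma 2.7 holds with $y_p=0$. The bound (3) becomes $\tilde O(n^{1/4+89\varepsilon/2})=\tilde O(\alpha)$. The rest of the proof is unchanged, and $1/2-1/182<0.495$. ∎

## 3 Small Unions

Recall that $\lambda=k/(10M)$, $\gamma=4\Lambda\tau^4$, and $\beta\ge(10M)^{1/4}\gamma^{5/2}$. We prove Lemma 2.9 in the form used above.

**Lemma 3.1.** *Let $(O_j)_{j\in J}$ be subsets of $E$ of size at most $\tau^2$, with every edge in at most $\lambda\tau^2$ of them. In polynomial time we can compute a list $\mathcal L$ of subsets of $E$ with the following property.*

*Let $J^*\subseteq J$ satisfy $k/10\le|J^*|\le k$. For $j\in J^*$, let $A_j\subseteq O_j$ be nonempty, and suppose that $|\bigcup_{j\in J^*}A_j|\le M$. Then some $C\in\mathcal L$ satisfies $A_j\subseteq C$ for at least $\max\{1,\lambda|C|/(2\beta)\}$ indices $j\in J^*$.*

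*Proof.* **The list.** For $I\subseteq J$, let $C(I,\theta)$ be the set of edges that lie in $O_j$ for at least $\theta$ indices $j\in I$. Then
$$
|C(I,\theta)|\le\tau^2|I|/\theta. \tag{4}
$$
Enumerate an edge $e_0$ and four powers of two $\theta_1,\dots,\theta_4\in[1,n^2]$. Put $C_0=\{e_0\}$, and for $i=1,\dots,4$ put
$$
I_i=\{j\in J:O_j\cap C_{i-1}\ne\emptyset\},\qquad C_i=C(I_i,\theta_i).
$$
The list $\mathcal L$ consists of all sets $C_i$ obtained in this way.

**Pruning.** Fix $J^*$ and the sets $A_j$. Suppose that some nonempty $S\subseteq\bigcup_{j\in J^*}A_j$ meets fewer than $\lambda|S|$ of the sets $A_j$. Delete the indices of those sets from $J^*$, and repeat. The successive sets $S$ are disjoint, so fewer than $\lambda M=k/10$ indices are deleted. Thus $J^*$ remains nonempty, and at the end
$$
\text{every }S\subseteq\textstyle\bigcup_{j\in J^*}A_j\text{ meets at least }\lambda|S|\text{ of the sets }A_j. \tag{5}
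$$

**Growth.** Choose $e_0\in\bigcup_{j\in J^*}A_j$, and let $J_1=\{j\in J^*:e_0\in A_j\}$. By (5), $|J_1|\ge\lambda$. We choose the thresholds one at a time, maintaining nonempty sets $J_i\subseteq J^*\cap I_i$ with
$$
|I_i|\le\tau^2\gamma^{i-1}|J_i|. \tag{6}
$$
This holds for $i=1$, because $|I_1|\le\lambda\tau^2$.

At step $i$, let $S_\theta$ be the set of edges that lie in $A_j$ for at least $\theta$ indices $j\in J_i$. Then $S_\theta\subseteq C(I_i,\theta)$. Also, $S_\theta\neq\emptyset$ only if $\theta\le n^2$, which holds for at most $\Lambda$ powers of two. Put $\bar\theta=\lambda\gamma^i/(4\Lambda\beta)$.

*Case 1: every power of two $\theta$ with $1\le\theta<\bar\theta$ satisfies $|S_\theta|\le|J_i|/(4\Lambda\theta)$.* For each such $\theta$, at most $2\theta|S_\theta|\le|J_i|/(2\Lambda)$ indices $j\in J_i$ have an edge of $A_j$ in $S_\theta\setminus S_{2\theta}$. Let $\theta_i$ be the least power of two that is at least $\max\{1,\bar\theta\}$. At least half of the indices $j\in J_i$ then satisfy $A_j\subseteq S_{\theta_i}\subseteq C_i$. In particular $\theta_i\le n^2$. By (4) and (6),
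$$
|C_i|\le\tau^4\gamma^{i-1}|J_i|/\bar\theta=\beta|J_i|/\lambda .
$$
So $C_i$ is the required set.

*Case 2: some such $\theta$ satisfies $|S_\theta|>|J_i|/(4\Lambda\theta)$.* Take $\theta_i=\theta$ and $J_{i+1}=\{j\in J^*:A_j\cap S_\theta\ne\emptyset\}$. Then $J_{i+1}\subseteq I_{i+1}$, where $I_5$ is defined by the same rule as before. By (5),
$$
|J_{i+1}|>\frac{\lambda|J_i|}{4\Lambda\theta}>\frac{\beta}{\gamma^i}|J_i| .
$$
Moreover, (4) and (6) give
$$
|I_{i+1}|\le\lambda\tau^2|C_i|\le\frac{\lambda\tau^6\gamma^{i-1}|J_i|}{\theta}\le\tau^2\gamma^i|J_{i+1}| ,
$$
so (6) is maintained.

If Case 2 occurred four times, we would have $|J_5|>\lambda\beta^4/\gamma^{10}\ge k$. This is impossible, so Case 1 occurs for some $i\le4$. ∎

## 4 Long Routes

This section proves Lemma 2.7. Fix a thin pair $p$. Recall that we must either certify that $p$ is rich or find a vector $y_p$, with $x\cdot y_p\le 1/100$, that gives weight at least one to every path with a remote core.

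Call a simple path *taut* if each subpath $a\leadsto b$ that contains a light edge has length less than $\Lambda\,\mathrm{rt}(a,b)$. We use two lemmas, proved in Sections 4.2 and 4.3.

**Lemma 4.1.** *Let $m=\lfloor\alpha/100\rfloor$. Suppose that $p$ has $m$ routes, each of price greater than $H$ and each a concatenation of two taut paths. Suppose also that every start, every end, and every light edge is used by at most $\Lambda$ of these routes. Then $p$ is rich.*

**Lemma 4.2.** *Let $\mathcal B$ be a family of taut paths, and let $X\subseteq V$. Suppose that $h\geq 1$ light edges with both endpoints in $X$ are marked on each path, and that each edge is marked on at most $\Lambda$ paths. Then $|\mathcal B|\,h^{3/2}=\tilde O(|X|^2)$.*

### 4.1 Proof of Lemma 2.7

The *resources* are the light edges, the vertices of $V_p$ in the role of a start, and the vertices of $V_p$ in the role of an end. There are at most $2n^2$ resources. Give each weight 1, and let $Y$ denote the current total weight. The weight of a route is the sum of the weights of its start, its end, and its light edges, counted with multiplicity.

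Repeat the following step up to $m$ times. If no remote route has weight at most $Y/m$, stop. Otherwise, choose a remote route of minimum weight, and of minimum length subject to that. Double the weight of every resource it uses.

Each step multiplies $Y$ by at most $1+1/m$, so $Y\le6n^2$ throughout. The weights are therefore polynomially bounded integers. To carry out a step, enumerate the triples $(u,v,w)$ that admit no route of price at most $H$. For each, use dynamic programming to find the shortest walk from $u$ through $v$ to $w$ of each weight up to $Y/m$.

**Suppose that all $m$ steps are completed.** Every resource was used by at most $\log_2(6n^2)\le\Lambda$ chosen routes. Split a chosen route at a vertex $v$ that witnesses its remoteness. Replacing either half by a walk with the same endpoints and no greater length gives another remote route.

Hence neither half contains a cycle. Also, if a subpath $a\leadsto b$ of either half contains a light edge, then its length is less than $d_{F_0}(a,b)$. Otherwise we could replace it by free edges and reduce the weight. Since $d_{F_0}(a,b)\le\Lambda\,\mathrm{rt}(a,b)$, both halves are taut. A remote route has price greater than $H$, so Lemma 4.1 certifies that $p$ is rich.

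**Suppose that the process stops earlier.** Scale all weights by $m/Y$. Their total is now $m$, and every remote route has weight greater than 1. Form $y_p$ as a sum of the following terms: each light edge receives its own weight, each entry edge receives the weight of its head as a start, and each exit edge receives the weight of its tail as an end.

By (M) and the definition of light edges, $x\cdot y_p\le m/\alpha\le1/100$. If the core of $P$ is remote, then by Claim 2.3, $y_p(P)$ is at least the weight of the core. This exceeds 1. ∎

### 4.2 Many long routes make a pair rich

*Proof of Lemma 4.1.* Greedily keep at least $m/(2\Lambda)$ routes with distinct starts and distinct ends. All prices are at most $2n$. So there is a power of two $h>H/4$ such that $m_0\ge m/(2\Lambda^2)$ of these routes have price in $[2h,4h)$. Discard the others.

On each route, choose one of its two taut paths that has at least $h$ light edges, and mark $h$ of those edges. The endpoints of the marks are the *stops* of the route. Each route has at most $2h$ stops. At every vertex, sort the routes that stop there by nondecreasing value at that visit, breaking ties arbitrarily. Put
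$$
\Delta=\lfloor m_0h/(16Q)\rfloor=\tilde\Omega(h/g).
$$

Call a mark of a route $R$ *good* if, at each of its two endpoints, at least $\Delta$ routes follow $R$ in the order. At a given vertex, at most $\Delta$ routes have fewer than $\Delta$ followers, and each of them has at most two marks there. So at most $2\Delta Q\le m_0h/8$ marks are not good. Hence at least $m_0/2$ routes have at least $h/2$ good marks.

On each of these routes, call the tails of the first $h/4$ good marks *early stops*. There are at least $m_0h/8$ early stops in total. At each vertex, discard the last $\Delta$ early stops in the order. This discards at most $\Delta Q\le m_0h/16$ of them. Therefore at least $m_0/4$ routes retain an early stop.

Fix such a route $R$ and a retained early stop $v$. There is a set $\mathcal B$ of $\Delta$ routes that follow $R$ at $v$ and have $v$ as an early stop. On each route in $\mathcal B$, select $h/4$ good marks that come after $v$. Let $X$ be the set of their endpoints. Lemma 4.2 gives
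$$
|X|=\tilde\Omega(\Delta^{1/2}h^{3/4}).
$$

Every $v'\in X$ is an endpoint of a selected mark on some $R'\in\mathcal B$, and at least $\Delta$ routes $R''$ follow $R'$ at $v'$. Follow $R$ to $v$, then $R'$ to $v'$, and then $R''$ to its end. After the first switch, the value at $v'$ is at most that of $R'$, so the second switch is valid too. The result is a route of price at most $12h$.

Each $R''$ has at most $2h$ stops, and the routes have distinct ends. So the number of ends reached from the start of $R$ is at least
$$
\frac{|X|\Delta}{2h}=\tilde\Omega(\Delta^{3/2}h^{-1/4})=\tilde\Omega(h^{5/4}g^{-3/2}).
$$
We have found $n_1\geq m_0/4=\tilde\Omega(Q/g)$ starts, each with $n_2=\tilde\Omega(h^{5/4}g^{-3/2})$ ends. Thus
$$
n_1n_2=\tilde\Omega\big(Qh\,(h/g^{10})^{1/4}\big).
$$
The hidden factors do not depend on $c$, and $h>g^{10}\Lambda^c/4$. For a large enough constant $c$, we get $n_1n_2\ge12Qh$. Finally, $g\le n_1\le Q$, and so $n_2\ge12h\ge g$. Hence $p$ is rich, with price bound $12h$. ∎

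### 4.3 Taut paths in a small vertex set

We use a weak form of Seymour's theorem. The version for arcs follows from the version for vertices by passing to the line digraph.

**Theorem 4.3** ([Sey95]). *Suppose that the arcs of a directed multigraph have nonnegative weights of total at most $\omega$, and that every directed cycle has weight at least 1. Then the graph can be made acyclic by deleting $O(\omega\log^2(\omega+2))$ arcs.*

*Proof of Lemma 4.2.* Assume $\mathcal B\ne\emptyset$. Put $N=|X|$, $K=\lfloor\sqrt h\rfloor\le N$, and $\Gamma=\Lambda^3$. Keep $K^2$ marks on each path. Divide the path into $K$ consecutive subpaths, called *windows*, with $K$ marks each. There are $T=|\mathcal B|K^2$ marks in total, and it suffices to prove that $T=\tilde O(N^2/K)$.

A mark $(a,b)$ in a window $\sigma$ is *cyclic* if $d(b,a)\le\Gamma\ell(\sigma)$. Otherwise it is *acyclic*.

**Case 1: at least $T/2$ marks are cyclic.** Put $q=\lceil24\Gamma\Lambda N/K\rceil=\tilde O(N/K)$. We form disjoint groups of vertices as follows.

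Process the unordered pairs in $X$ with finite roundtrip distance, in nondecreasing order of that distance. *Record* a pair if neither of its vertices belongs to a group yet. As soon as an ungrouped vertex has $q$ recorded pairs with other ungrouped vertices, these $q+1$ vertices become a group.

There are at most $N/q$ groups. Charge each recorded pair to the vertex that is grouped first, choosing arbitrarily if there is a tie or neither is ever grouped. Each vertex is charged at most $q$ times. So at most $qN$ pairs are recorded, and they account for at most $2\Lambda qN$ marks.

Say that a window $\sigma$ is *attached* to a group if it contains a vertex of the group and the group has roundtrip diameter at most $4\Gamma\ell(\sigma)$. Consider a cyclic mark $(a,b)$ in $\sigma$ whose pair is not recorded. One endpoint was already in a group when the pair was processed. That group has diameter at most $2\,\mathrm{rt}(a,b)\le4\Gamma\ell(\sigma)$. So $\sigma$ is attached to it.

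Suppose that $j\ge3$ windows of one path are attached to a group of diameter $\rho>0$. Take the subpath from a group vertex in the first of these windows to a group vertex in the last. It contains $j-2$ whole attached windows. So it contains a light edge and has length at least $(j-2)\rho/(4\Gamma)$. By tautness, its length is less than $\Lambda\rho$. Hence $j\le6\Gamma\Lambda$.

On each path, the attached windows therefore contain at most $(N/q)\cdot6\Gamma\Lambda\cdot K\le K^2/4$ marks. Counting the cyclic marks gives
$$
T/2\le2\Lambda qN+T/4,
$$
so $T=\tilde O(N^2/K)$.

**Case 2: at least $T/2$ marks are acyclic.** Let $W$ be the number of windows with at least $K/4$ acyclic marks. Then $T/(4K)\le W\le\Lambda n^2$.

In each such window $\sigma$, select the first, third, fifth, and subsequent odd-numbered acyclic marks. Write them in order as $(a_1,b_1),\dots,(a_j,b_j)$, where $j\ge K/8$. Add the arcs
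$$
a_1\to b_1\to a_2\to b_2\to\dots\to a_j\to b_j
$$
to an auxiliary multigraph on $X$. Each arc represents a subpath of $\sigma$ that contains an acyclic mark. Give the arc weight equal to the length of that subpath divided by $\Gamma\ell(\sigma)$. The total weight is at most $W/\Gamma$.

Consider a directed cycle in the multigraph, and let $\sigma$ be the longest window that contributes an arc to it. The corresponding closed walk in $G$ passes through an acyclic mark of $\sigma$, so its length exceeds $\Gamma\ell(\sigma)$. The cycle therefore has weight at least 1.

By Theorem 4.3, deleting $O(W\log^2n/\Gamma)\le W/2$ arcs makes the multigraph acyclic. Number $X$ from 1 to $N$ in a topological order. At least $W/2$ windows lose no arc, and in each of them $a_1<b_1<\dots<a_j<b_j$. The differences $b_i-a_i$ in such a window sum to at most $N$. So at least $j/2\ge K/16$ of them are at most $2N/j\le16N/K$.

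At most $16N^2/K$ edges $(a,b)$ satisfy $0<b-a\le16N/K$, and each is marked at most $\Lambda$ times. Consequently,
$$
\frac T{128}\le\frac W2\cdot\frac K{16}\le\frac{16\Lambda N^2}{K}.
$$
This completes the proof. ∎

## 5 Integrality Gap of the Flow LP

This section proves Theorem 1.4. Recall that $\kappa\geq 6$ is fixed and that all edges have length one. The notation is independent of the previous sections.

Let $r=\lfloor\kappa/2\rfloor-1$, so that $\kappa-3\le2r\le\kappa-2$. Fix an integer $m>2r$ and let $L$ tend to infinity. Constants may depend on $\kappa$ and $m$. Write $[L]=\{1,\dots,L\}$, and put
$$
N=L^m,\qquad q=N/(mL^2),\qquad B=[(2r+1)L]^m .
$$
By the pigeonhole principle, there is a set $A\subseteq[L]^m$ of at least $q$ vectors of equal Euclidean norm. Similarly, for each $a\in A$ there is an integer $c_a$ such that $S_a=\{b\in[L]^m:\langle a,b\rangle=c_a\}$ has at least $q$ elements.

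### 5.1 Graph construction

For all $i\in[r]$, $u\in B$, and $y\in A$, choose $\pi_i(u,y)\in[L]^m$ independently and uniformly at random.

The layers of the graph are, in order, the sources, copies $V_0,\dots,V_{2r}$ of $B\times B$, and the sinks. There is a source $s_{u,a}$ for each $u\in[L]^m$ and $a\in A$. There is a sink $t_{u,a,c}$ for each $u\in B$, $a\in A$, and $c\in[(2r+1)mL^2]$. We include the following *layer edges* whenever both endpoints exist.

* From $s_{u,a}$ to $(u,b)\in V_0$, for each $b\in S_a$.
* From $(u,b)\in V_{2i-2}$ to $(u+y,\ b+\pi_i(u,y))\in V_{2i-1}$, for each $y\in A$.
* From $(u,b)\in V_{2i-1}$ to $(u,\ b+a)\in V_{2i}$, for each $a\in A$. This edge has *type $a$*.
* From $(u,b)\in V_{2r}$ to $t_{u,a,\langle a,b\rangle}$, for each $a\in A$.

Let $\Pi_i(u,y)=\sum_{j=1}^i\pi_j(u+(j-1)y,\,y)$. For every $(u,y,a)\in[L]^m\times A\times A$, add a *demand edge* from $s_{u,a}$ to $t_{u+ry,\,a,\,c}$, where
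$$
c=c_a+r\|a\|^2+\langle a,\Pi_r(u,y)\rangle .
$$

Finally, add a *bypass* between each two consecutive layers. It is a new path with $\kappa-2$ edges, together with edges from the whole earlier layer to its first vertex and from its last vertex to the whole later layer. The graph has $n=O(N^2L^2)$ vertices.

**Claim 5.1.** *Consider the demand edge for $(u,y,a)$. The other paths of length at most $\kappa$ between its endpoints are exactly $|S_a|$ edge-disjoint paths, one for each $b\in S_a$. The path for $b$ meets $V_{2i-1}$ at*
$$
\big(u+iy,\ \ b+\Pi_i(u,y)+(i-1)a\big) \tag{7}
$$
*and leaves that vertex by an edge of type $a$.*

*Proof.* A bypass takes $\kappa$ edges to advance one layer, so such a path uses only layer edges. Let it enter $V_0$ at $(u,b)$, and let $y_1,a_1,\dots,y_r,a_r\in A$ be the vectors it uses.

The first coordinate gives $\sum_i y_i=ry$. All these vectors have the same norm, so every $y_i$ equals $y$. The condition at the sink then gives $\sum_i\langle a,a_i\rangle=r\|a\|^2$, so every $a_i$ equals $a$.

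Conversely, each $b\in S_a$ gives a path with $2r+2\le\kappa$ edges. Different choices of $b$ give different vertices in every layer $V_i$. ∎

### 5.2 Proof of Theorem 1.4

**The fractional solution.** Give capacity 1 to the $O(n)$ bypass edges, $1/q$ to the layer edges, and 0 to the demand edges. Each bypass edge carries its own flow. Each layer edge sends its flow through a bypass. Each demand edge splits its flow equally among the paths of Claim 5.1. Every vertex has at most $N$ outgoing layer edges, so the LP value is $O(n+nN/q)=O(N^2L^4)$.

**Integral solutions.** Put $J=\lfloor N^{2-1/r}/4\rfloor$. Fix $a\in A$ and sets $Y_i\subseteq V_{2i-1}$ with $\sum_i|Y_i|\le J$. Say that these sets *cover* $(u,y)\in[L]^m\times A$ if, for some $b\in S_a$, the vertex (7) lies in $Y_i$ for every $i$. We bound the probability that they cover every $(u,y)$.

Call $(i,u')$ *dense* if more than $2J/N$ vertices of $Y_i$ have first coordinate $u'$. At most $N/2$ such pairs are dense. Each equals $(i,u+iy)$ for at most $|A|$ choices of $(u,y)$. So for at least $N|A|/2$ choices of $(u,y)$, no $(i,u+iy)$ is dense.

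Fix one of these choices. Given $\Pi_1,\dots,\Pi_{i-1}$, the vector $\Pi_i(u,y)$ is uniform over $N$ values. A union bound over $b$ shows that $(u,y)$ is covered with probability at most
$$
N\,(2J/N^2)^r\le1/2 .
$$
Different choices of $(u,y)$ depend on disjoint sets of the random vectors $\pi_j$. Hence all of them are covered with probability at most $2^{-N|A|/2}$.

There are at most $N(n+1)^J$ choices of $a$ and $(Y_i)$. Since $m>2r$, we have $J\log n=o(N|A|)$. So for large $L$ we can fix the vectors $\pi_j$ such that, for every $a$, no sets of total size at most $J$ cover all $(u,y)$.

Now let $F$ be a $\kappa$-spanner. Replace each demand edge in $F$ by one of its paths from Claim 5.1. The resulting set has at most $\kappa|F|$ edges, and it contains such a path for every demand edge. For each $a$, the tails of its edges of type $a$ cover all $(u,y)$, so there are more than $J$ of them. Therefore
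$$
|F|\ge|A|J/\kappa=\Omega(N^{3-1/r}L^{-2}).
$$

The integrality gap is thus $\Omega(N^{1-1/r-6/m})$, and $n=O(N^{2+2/m})$. For a large enough constant $m$, the gap is $\Omega(n^{1/2-1/(2r)-\eta})$. Since $2r\ge\kappa-3$, Theorem 1.4 follows. ∎
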